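# Periodic Data Rigidity without Uniform Hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a topological conjugacy between two arbitrary smooth surface diffeomorphisms which preserves the multipliers of the saddles also preserves the Lyapunov exponents of every ergodic measure of positive entropy. Such a conjugacy is smooth along the unstable manifolds of every SRB measure of positive entropy, and Whitney smooth on the Pesin set of an area preserving map. For real-analytic area preserving maps it is locally analytic, at almost every point, on the support of each ergodic component of positive entropy. This removes the Anosov hypothesis from a theorem of de la Llave, Marco and Moriyón.

## 1. Introduction

Throughout, $f:M\to M$ and $g:N\to N$ are $C^r$ diffeomorphisms of closed manifolds, $r\in\{2,3,\dots,\infty\}$, and $h:M\to N$ is a homeomorphism with $h\circ f=g\circ h$. We fix an ergodic $f$-invariant probability measure $\mu$ and write
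$$\nu=h_*\mu .$$

Suppose that $M$ and $N$ are surfaces and that $\mu$ has positive entropy. Then $\nu$ has the same entropy. By Ruelle's inequality each of the two measures has one positive Lyapunov exponent $\chi^u$ and one negative exponent $\chi^s$. Almost every point $x$ has an unstable curve $W^u(x)$ and a stable curve $W^s(x)$.

The *unstable* and *stable multipliers* of a saddle $p$ of period $n$ are the moduli $\lambda^u(p)>1>\lambda^s(p)$ of the eigenvalues of $Df^n(p)$. The saddle is *related to* $\mu$ if, for a set of points $x$ of positive measure, $W^u(x)$ has a transverse intersection with $W^s(p)$ and $W^s(x)$ has one with $W^u(p)$; compare [HHTU]. Let
$$\mathcal P_\mu=\{p \mid p \text{ is a saddle related to }\mu \text{ and } h(p)\text{ is a saddle related to }\nu\}.$$
We say that $h$ *preserves the unstable multipliers of $\mu$* if $\lambda^u(h(p))=\lambda^u(p)$ for all $p\in\mathcal P_\mu$, and similarly for the stable multipliers. If corresponding saddles of $f$ and $g$ always have the same multipliers, both conditions hold for every $\mu$.

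**Theorem A.** *Let $M$ and $N$ be surfaces and let $\mu$ have positive entropy.*

1) *If $h$ preserves the unstable multipliers of $\mu$, then $\chi^u(\nu)=\chi^u(\mu)$.*

2) *If $\mu$ is an SRB measure, the following are equivalent:*
   - *$h$ preserves the unstable multipliers of $\mu$;*
   - *$\nu$ is an SRB measure;*
   - *$h:W^u(x)\to W^u(h(x))$ is a $C^r$ diffeomorphism for $\mu$-almost every $x$.*

3) *If $\mu$ is absolutely continuous, the following are equivalent:*
   - *$h$ preserves the stable and the unstable multipliers of $\mu$;*
   - *$\nu$ is absolutely continuous;*
   - *there are compact sets $E$, with $\mu(E)$ arbitrarily close to $1$, such that $h|E$ extends to a $C^{r-1}$ diffeomorphism between neighborhoods of $E$ and $h(E)$.*

4) *Suppose that $\mu$ is absolutely continuous, that the conditions in 3) hold, and that $f$ and $g$ are real-analytic and preserve real-analytic area elements. Then there is an invariant, relatively open set $\Omega\subset\operatorname{supp}\mu$ with $\mu(\Omega)=1$, near each point of which $h|\operatorname{supp}\mu$ extends to a real-analytic local diffeomorphism. In particular, if $\operatorname{supp}\mu=M$, then $h$ is real-analytic on an open dense set.*

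No hyperbolicity is assumed of $f$ or $g$, and no modulus of continuity of $h$. Homoclinic tangencies and elliptic islands are allowed. Thus the topological class of a surface diffeomorphism, together with its multipliers, decides whether it has an SRB measure, or an absolutely continuous invariant measure, of positive entropy. By Young's formula [Y] the same data determine the Hausdorff dimension of every ergodic measure of positive entropy.

The statement about exponents extends to all dimensions if both measures are *hyperbolic*, that is, have no zero exponent.

**Theorem B.** *Let $M$ and $N$ have any dimension and let $\mu$ and $\nu$ be hyperbolic. Suppose that $p$ and $h(p)$ have the same Lyapunov exponents whenever both are hyperbolic periodic points. Then $\mu$ and $\nu$ have the same Lyapunov exponents. In particular, $\mu$ is an SRB measure if and only if $\nu$ is.*

For Anosov diffeomorphisms of the two-torus, the smoothness of a conjugacy which preserves multipliers is due to de la Llave, Marco and Moriyón [MM], [L1], [L2]. Recent progress in higher dimensions, such as [KS] and [W], also concerns Anosov maps.

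The closest earlier work is [L2]. There, as in [SS] for expanding circle maps, smoothness is obtained from the densities of invariant measures, and the method is carried over to non-uniformly hyperbolic systems. The passage from measures to smoothness in 2) and 3) follows that method. We include the proofs in the form needed here.

Our main contribution is the passage from periodic orbits to measures for an arbitrary conjugacy, which to our knowledge was not available. By Katok's closing lemma [K2] the exponents of a hyperbolic measure are approximated by those of periodic orbits (see also [WS]). But when the lemma is applied to $f$ and to $g$, nothing says that the two resulting orbits correspond under $h$. The charts in which $g$ looks hyperbolic can be exponentially small, and continuity of $h$ gives no estimate at that scale. We replace the missing estimate by a connectedness argument, Lemma 2.5.

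The proof of 4) compares long passages near a saddle in Moser's normal form. Such passages were used in [DKL] and [O] to study the length spectrum of analytic dispersing billiards.

Global smoothness cannot be expected in Theorem A. Katok's Bernoulli map of the disc [K1] extends by the identity to the sphere, and it then commutes with every homeomorphism supported in the complementary disc. For general horseshoes the multipliers determine only the Lipschitz conjugacy class [PR]. In dimension four smoothness fails even for Anosov maps [L2]. We do not settle the following.

**Question.** *Suppose that the conditions in Theorem A.3 hold, with $r=\infty$ and $\operatorname{supp}\mu=M$. Is $h$ smooth on some open set?*

The facts from Pesin theory that we use are stated in the Appendix.

## 2. Orbits in Pesin Charts

In this section the dimension $d$ is arbitrary, $\mu$ and $\nu$ are hyperbolic, and nothing is assumed about periodic points. Let $\chi>0$ be the smallest absolute value of an exponent of $\mu$ or $\nu$, and put $\kappa=\chi/2$. We use the charts $\Phi_x$, the radii $\rho(x)$ and the boxes $B(\cdot)$ of the Appendix, for $f$ and for $g$. Their parameter $\epsilon<\kappa$ is taken so small that
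$$e^{-\chi+\epsilon}+\epsilon<e^{-\kappa},\qquad e^{\chi-\epsilon}-\epsilon>e^{\kappa}.\tag{2.1}$$

**Definition 2.1.** A *block* is a nonempty compact set $K\subset M$ such that

1) the charts, radii and local invariant manifolds of $f$ at $x$, and of $g$ at $h(x)$, are defined for $x\in K$ and depend continuously on $x$, the manifolds in the $C^1$ topology;

2) every nonempty relatively open subset of $K$ has positive measure.

Blocks exist by Lusin's theorem, and $h(K)$ is a block for $g$. We denote by $\rho_0>0$ the minimum of the radii over $K$ and $h(K)$.

**Proposition 2.2.** *For almost every $x$, the map $h$ sends $W^s(x)$ onto $W^s(h(x))$ and $W^u(x)$ onto $W^u(h(x))$. It is a homeomorphism for the intrinsic topologies of these manifolds.*

**Proposition 2.3.** *For every $\sigma\in(0,\chi)$ there is a periodic point $p$ whose exponents are $\sigma$-close to those of $\mu$, and such that the exponents of $h(p)$ are $\sigma$-close to those of $\nu$. In the setting of Theorem A one can take $p\in\mathcal P_\mu$.*

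Both propositions will follow from three lemmas. Let $x,f^n(x)\in K$, $n\ge1$. Write $f_j=f_{f^j(x)}$ for the maps in the charts along this orbit. By (C3),
$$\rho(f^j(x))\ge\rho_0e^{-\epsilon\min(j,n-j)},\qquad 0\le j\le n.\tag{2.2}$$
A *chart orbit* is a sequence $v_0,\dots,v_n$ with $|v_j|\le\rho(f^j(x))$ and $v_{j+1}=f_j(v_j)$.

**Lemma 2.4.**

1) *Every chart orbit satisfies $|v_j|\le\max\{e^{-\kappa j}|v_0|,\ e^{-\kappa(n-j)}|v_n|\}$.*

2) *Let $0<\eta\le\rho_0$. For $a\in\mathbb R^s$ and $b\in\mathbb R^u$ with $|a|,|b|\le\eta$ there is a chart orbit $v(a,b)$ with*
$$v_0^s=a,\qquad v_n^u=b,\qquad |v_0^u|,\,|v_n^s|\le e^{-\kappa}\eta .$$
*It depends continuously on $(a,b)$, and $v(0,0)=0$.*

*Proof.* Write $f_j=A_j+R_j$ with $A_j=Df_j(0)$. Then $R_j(0)=0$, and $R_j$ is $\epsilon$-Lipschitz on its box.

By (2.1) we always have $|v_{j+1}^s|\le e^{-\kappa}|v_j|$. If $|v_j^u|\ge|v_j^s|$, then also $|v_{j+1}^u|\ge e^\kappa|v_j|$. So the condition $|v^u|\ge|v^s|$ persists once it holds. If it holds at time $j$, then $|v_n|\ge e^{\kappa(n-j)}|v_j|$. If it fails at time $j$, it fails at all earlier times, and $|v_j|\le e^{-\kappa j}|v_0|$. This proves 1).

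For 2) consider all sequences with $|v_j|\le\eta_j=\eta e^{-\kappa\min(j,n-j)}$. By (2.2) they lie in the boxes. Define $v\mapsto w$ by $w_0^s=a$, $w_n^u=b$ and
$$w_{j+1}^s=f_j(v_j)^s,\qquad w_j^u=A_j^{-1}\big(v_{j+1}^u-R_j(v_j)^u\big),\qquad 0\le j<n.$$
Since $e^{-\kappa}\le\eta_{j+1}/\eta_j\le e^\kappa$, the inequalities (2.1) give $|w_j|\le\eta_j$. They also show that this map contracts the supremum norm by the factor $e^{-\kappa}$, and that $|w_0^u|,|w_n^s|\le e^{-\kappa}\eta$. Its fixed point is the required orbit. $\square$ (Lemma 2.4)

The next lemma says that a connected set which is small at two visits to the block cannot leave the charts in between, however small these become.

**Lemma 2.5.** *For every $\eta\in(0,\rho_0)$ there is $\delta>0$ with the following property. Let $x,f^n(x)\in K$, and let $J\ni x$ be a connected set with*
$$\operatorname{diam}J<\delta,\qquad \operatorname{diam}f^n(J)<\delta .$$
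*Then for every $z\in J$ there is a chart orbit with $f^j(z)=\Phi_{f^j(x)}(v_j)$ for $0\le j\le n$, and $|v_0|,|v_n|\le\eta$. The same holds for $g$ and $h(K)$.*

*Proof.* Choose $\delta$ so that $\Phi_y(B(\eta))$ contains the $\delta$-ball around $y$ for all $y\in K$. Let
$$J_0=\{z\in J\mid f^j(z)\in\Phi_{f^j(x)}\big(B(\rho(f^j(x)))\big)\text{ for }0\le j\le n\}.$$
This set is closed in $J$ and contains $x$. The coordinates $v_j$ of the orbit of a point $z\in J_0$ form a chart orbit, and $|v_0|,|v_n|\le\eta$ by the choice of $\delta$. Lemma 2.4(1) and (2.2) give
$$|v_j|\le\eta e^{-\kappa\min(j,n-j)}<\rho(f^j(x)).$$
These finitely many inequalities are strict, so $J_0$ is also open in $J$. Hence $J_0=J$. $\square$ (Lemma 2.5)

**Lemma 2.6.** *Given $\chi_1\ge\dots\ge\chi_d$ and $\sigma>0$, the following holds for small $\epsilon$ and all $n$. Suppose that each of the matrices $B_0,\dots,B_{n-1}$ is within $2\epsilon$ of a matrix as in* (C1). *Then the eigenvalues $\lambda_i$ of $B_{n-1}\cdots B_0$, ordered by decreasing modulus, satisfy $|\frac1n\log|\lambda_i|-\chi_i|<\sigma$.*

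*Proof.* Put $S_k=\chi_1+\dots+\chi_k$ and $s_k=\frac1n\log|\lambda_1\cdots\lambda_k|$. In the Euclidean norm $\|\wedge^kB_j\|\le e^{S_k+O(\epsilon)}$. Hence $s_k\le S_k+O(\epsilon)$.

Suppose that $\chi_k>\chi_{k+1}$ and that $A$ is as in (C1). Then $\wedge^kA$ preserves the line through $e_1\wedge\dots\wedge e_k$ and stretches it by at least $e^{S_k-k\epsilon}$. It also preserves the orthogonal complement, where its norm is at most $e^{S_k-(\chi_k-\chi_{k+1})+k\epsilon}$. So for small $\epsilon$ each $\wedge^kB_j$ preserves the cone of angle $\pi/4$ around this line. On that cone it multiplies the component along the line by at least $e^{S_k-O(\epsilon)}$.

Therefore $s_k\ge S_k-O(\epsilon)$ for such $k$, and clearly also for $k=0$ and $k=d$. Between these indices $S_k$ is linear and $s_k$ is concave. Thus $s_k=S_k+O(\epsilon)$ for every $k$. $\square$ (Lemma 2.6)

*Proof of Proposition 2.2.* Fix a block $K$, and take the number $\delta$ that Lemma 2.5 gives for $g$ and $\eta=\rho_0/2$. Almost every $x$ visits $K$ infinitely often.

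Let $D\ni x$ be an intrinsically compact connected subset of $W^s(x)$. Then $\operatorname{diam}f^n(D)\to0$. Since $h$ is uniformly continuous, there is $m$ with $f^m(x)\in K$ and $\operatorname{diam}g^n(h(D))<\delta$ for all $n\ge m$. Apply Lemma 2.5 to $g^m(h(D))$ and to each later visit to the block. It shows that every point of this set starts an infinite chart orbit with $|v_0|\le\rho_0/2$. Hence
$$h(D)\subset g^{-m}\big(W^s_{loc}(g^m(h(x)))\big).$$
The right hand side is a compact disc in $W^s(h(x))$, on which the intrinsic and the ambient topology agree. So $h$ maps $W^s(x)$ continuously into $W^s(h(x))$.

The same argument applies to $h^{-1}$. Passing to $f^{-1}$ and $g^{-1}$ gives the statement for unstable manifolds. $\square$ (Proposition 2.2)

*Proof of Proposition 2.3.* Take $\epsilon$ so small that Lemma 2.6 applies to the exponents of $\mu$ and to those of $\nu$. Fix a block $K$. Let $\delta$ be given by Lemma 2.5 for $g$ and the size $\rho_0/10$. Choose $\eta\le\rho_0/10$ such that
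$$\operatorname{diam}h(\Phi_y(B(\eta)))<\delta\qquad\text{for all }y\in K.$$
By Poincaré recurrence there are $x,f^n(x)\in K$ arbitrarily close to each other. So the transition maps
$$T=\Phi_x^{-1}\circ\Phi_{f^n(x)},\qquad T'=\Phi_{h(x)}^{-1}\circ\Phi_{g^n(h(x))}$$
can be made as $C^1$-close to the identity as we wish.

For the orbits $v=v(a,b)$ of Lemma 2.4(2), consider the continuous map
$$(a,b)\mapsto\big((Tv_n)^s,\ v_0^u+v_n^u-(Tv_n)^u\big).$$
If $|T-\mathrm{id}|\le(1-e^{-\kappa})\eta$ on $B(\eta)$, it sends the set $\{|a|,|b|\le\eta\}$ into itself. By Brouwer's theorem it has a fixed point, and there $Tv_n=v_0$. Hence $p=\Phi_x(v_0)$ satisfies $f^n(p)=p$.

Now consider
$$J=\{\Phi_x(v_0(a,b))\mid |a|,|b|\le\eta\}.$$
This set is connected and contains both $x$ and $p$. Moreover $J\subset\Phi_x(B(\eta))$ and $f^n(J)\subset\Phi_{f^n(x)}(B(\eta))$. So Lemma 2.5 applies to $h(J)$. It shows that the $g$-orbit of $h(p)$ is a chart orbit $v'_0,\dots,v'_n$ along the orbit of $h(x)$, with $|v_0'|,|v_n'|\le\rho_0/10$. Since $g^n(h(p))=h(p)$, we have $T'v_n'=v_0'$.

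The derivative $Df^n(p)$ is conjugate to
$$DT(v_n)\,Df_{n-1}(v_{n-1})\cdots Df_0(v_0),$$
and $Dg^n(h(p))$ is conjugate to the corresponding product along $v'$. Absorb the transition map in the adjacent factor. Then (C2) and Lemma 2.6 give the first assertion.

Assume now the setting of Theorem A. Center the periodic sequence of maps $f_0,\dots,f_{n-2},T\circ f_{n-1}$ at the points $v_j$. Restrict them to boxes of radii $\frac12\rho_0e^{-\epsilon\min(j,n-j)}$. By Lemma 2.4(1) and (2.2) these lie in the original boxes.

By the Hadamard–Perron theorem, $W^s(p)$ and $W^u(p)$ contain, in the chart at $x$, graphs through $v_0$ of slope at most $1/3$ over intervals of radius $\rho_0/4$. As $|v_0|\le\rho_0/10$, these graphs cross $W^u_{loc}(x)$ and $W^s_{loc}(x)$, respectively, transversally and at interior points. The crossings persist when $x$ is replaced by a nearby point of $K$, and such points form a set of positive measure. So $p$ is related to $\mu$. The same argument along $v'$ shows that $h(p)$ is related to $\nu$. $\square$ (Proposition 2.3)

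## 3. Proof of the Theorems

Letting $\sigma\to0$ in Proposition 2.3 proves Theorem A.1, and also the equality of the exponents in Theorem B. The measures $\mu$ and $\nu$ have the same entropy, and a measure with a positive exponent is SRB exactly when its entropy is the sum of its positive exponents. This completes the proof of Theorem B. It also shows that the first condition in Theorem A.2 implies the second.

From now on we are in the setting of Theorem A. The next two lemmas give the remaining implications of A.2. We use the affine parameters $t_x:W^u(x)\to\mathbb R$ described in the Appendix.

**Lemma 3.1.** *Let $\mu$ and $\nu$ be SRB measures. For almost every $x$ there is $a(x)\ne0$ such that*
$$t_{h(x)}\circ h=a(x)\,t_x\quad\text{on all of }W^u(x).$$
*Consequently $h:W^u(x)\to W^u(h(x))$ is a $C^r$ diffeomorphism. It is real-analytic if $f$ and $g$ are.*

*Proof.* Let $\xi$ and $\xi'$ be the partitions of the Appendix for $\mu$ and $\nu$, and let $\zeta=\xi\vee h^{-1}\xi'$. By Proposition 2.2, for almost every $x$ the atom $\zeta(x)$ contains a neighborhood of $x$ in $W^u(x)$. So a typical atom of $\xi$ is, up to a null set for its conditional measure, a countable union of atoms of $\zeta$. The conditional measure of $\mu$ on $\zeta(x)$ is therefore a multiple of $|dt_x|$.

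In the same way, the conditional measure of $\nu$ on $h(\zeta(x))$ is a multiple of $|dt_{h(x)}|$. By uniqueness of conditional measures, $h$ sends the first to the second. Since $h$ is monotone along the curve, the identity holds near $x$.

For some $\delta>0$, the set of points $x$ for which it holds within intrinsic distance $\delta$ of $x$ has positive measure. Almost every backward orbit visits this set infinitely often, and compact arcs of $W^u(x)$ shrink under backward iteration. Both $f$ and $g$ are linear in the affine parameters. So the identity holds on every compact arc of $W^u(x)$. $\square$ (Lemma 3.1)

**Lemma 3.2.** *If $h:W^u(x)\to W^u(h(x))$ is a $C^1$ diffeomorphism for almost every $x$, then $h$ preserves the unstable multipliers of $\mu$.*

*Proof.* Let $p\in\mathcal P_\mu$ have period $m$. Put $F=f^m$, $G=g^m$, $\lambda=\lambda^u(p)$ and $\lambda'=\lambda^u(h(p))$. Given a small $\sigma>0$, choose a neighborhood $V$ of $h(p)$ on which $\|DG\|\le\lambda'+\sigma$ in a suitable metric. Choose a small neighborhood $U$ of $p$ with $h(U)\subset V$.

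Since $p$ is related to $\mu$, there is an unstable arc on which $h$ is $C^1$ and which crosses $W^s(p)$ transversally. After iterating, the crossing lies on the local stable manifold of $p$, close to $p$. By the inclination lemma the arc contains subarcs $I_n$ such that $F^j(I_n)\subset U$ for $j\le n$, and
$$\operatorname{length}(I_n)\le C(\lambda-\sigma)^{-n},\qquad \operatorname{diam}F^n(I_n)\ge c>0.$$
Because $h^{-1}$ is uniformly continuous,
$$0<c'\le\operatorname{diam}G^n(h(I_n))\le C'(\lambda'+\sigma)^n(\lambda-\sigma)^{-n}.$$
Letting $n\to\infty$ and then $\sigma\to0$ gives $\lambda'\ge\lambda$. The saddle $h(p)$ is related to $\nu$, so the same argument for $h^{-1}$ gives $\lambda\ge\lambda'$. $\square$ (Lemma 3.2)

For Theorem A.3 we need a version of Journé's lemma [J] for sets of positive area; compare [L2] and [NT]. The proof is his interpolation argument.

**Lemma 3.3.** *Let $E\subset\mathbb R^2$ be compact and let $k\ge2$. Suppose that each $z\in E$ is the midpoint of two transverse regular $C^k$ arcs, which depend continuously on $z$ in the $C^k$ topology. Let $u$ be a function whose restrictions to these arcs are uniformly bounded in $C^k$. Let $E_0\subset E$ be a compact set on which $E$ has Lebesgue density one, uniformly.*

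*Then $u|E_0$ extends to a $C^{k-1}$ function. At each $z\in E_0$ its derivatives along the two arcs are those of $u$. If the hypotheses hold for every $k$, the extension can be taken $C^\infty$.*

*Proof.* Fix $x\in E_0$; all constants will be uniform in $x$. Take affine coordinates centered at $x$ in which its two arcs are tangent to the axes. Let $Q_t=[-t,t]^2$ and let $\sigma>0$ be small. For $t\le t_0(\sigma)$, the arcs through the points of $E\cap Q_t$ cross $Q_{2t}$ as horizontal and vertical graphs, of slope at most $\sigma$ and bounded $C^k$ norm.

By density we can choose $k$ points of $E$ within $\sigma t$ of the points $\frac{it}{k+1}(1,1)$, $1\le i\le k$. Their $2k$ arcs meet in a set $G_t$ of $k^2$ points. After rescaling, $G_t$ is a small perturbation of a fixed square grid. Hence there is a unique polynomial $P_t$, of degree less than $k$ in each variable, which equals $u$ on $G_t$. Moreover every polynomial $P$ of this type satisfies
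$$|\partial^\alpha P|\le Ct^{-|\alpha|}\max_{G_t}|P|\quad\text{on }Q_{2t}.\tag{3.1}$$

Let $A_t$ be the maximum over $Q_{2t}$ of the absolute values of the derivatives of $P_t$ of order $k$. Let $B_t$ be the corresponding maximum for the orders $1,\dots,k-1$. Put
$$m_t=1+\sigma A_t+B_t.$$
The pure derivatives $\partial_1^kP_t$ and $\partial_2^kP_t$ vanish. So when $P_t$ is differentiated $k$ times along one of the graphs, each partial derivative of order $k$ which survives is multiplied by a positive power of the slope. The $k$-th derivative of $u-P_t$ along any of the graphs is therefore at most $Cm_t$, with $C$ independent of $\sigma$.

On each of the $2k$ chosen graphs, $u-P_t$ has $k$ zeros whose mutual distances are comparable to $t$. Hence on these graphs
$$|u-P_t|\le Cm_tt^k.\tag{3.2}$$
Any other graph through a point of $E\cap Q_t$ crosses $k$ of the chosen ones, at points with the same kind of spacing. So (3.2) holds on it too, with a larger $C$.

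In particular (3.2) holds on $G_{t/2}$, and (3.1) gives
$$|\partial^\alpha(P_t-P_{t/2})|\le Cm_tt^{k-|\alpha|}\quad\text{on }Q_t.\tag{3.3}$$
It follows that $m_{t/2}\le(1+C\sigma+Ct)m_t$. Fix $\sigma$ and $t_0$ so that this factor is at most $\sqrt2$. Then $m_t\le Ct^{-1/2}$ for $t=2^{-i}t_0$.

By (3.3) the Taylor polynomials of degree $k-1$ of $P_t$ at $x$ converge to a polynomial $T_x$, and $|P_t-T_x|\le Ct^{k-1/2}$ on $Q_t$. Together with (3.2) this gives
$$|u(z)-T_x(z)|\le C|z-x|^{k-1/2}\tag{3.4}$$
for $z$ near $x$, either in $E$ or on one of the two arcs through $x$.

Let $x,y\in E_0$ be at small distance $t$. By (3.4), $|T_x-T_y|\le Ct^{k-1/2}$ on $E\cap Q_t$. By density this set contains a perturbed grid. As in (3.1) we get
$$|\partial^\alpha(T_x-T_y)(x)|\le Ct^{k-1/2-|\alpha|},\qquad|\alpha|\le k-1.$$
Whitney's extension theorem now gives the extension, and (3.4) gives its derivatives along the arcs. Finally, (3.4) determines $T_x$, because $x$ is a density point of $E$. So the jets obtained for different $k$ are compatible, and the $C^\infty$ form of Whitney's theorem gives the last assertion. $\square$ (Lemma 3.3)

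*Proof of Theorem A.3.* An absolutely continuous invariant measure of positive entropy, as considered here, is SRB for both the map and its inverse. So A.2 shows that the second condition implies the first. Clearly the third implies the second.

Assume the first condition. By A.2, applied to $f$ and to $f^{-1}$, the map $h$ is a $C^r$ diffeomorphism along almost every stable and unstable curve. By the theorems of Lusin and Egorov, there are finitely many disjoint compact sets $E_0$, of total $\mu$-measure arbitrarily close to $1$, on which Lemma 3.3 applies to the components of $h$ in local coordinates. Here we use that $\mu$ is absolutely continuous.

We obtain a $C^{r-1}$ map which equals $h$ on the union $E$ of these sets. At each point of $E$ its derivative maps the stable and the unstable line of $f$ onto those of $g$, so it is invertible. The map is injective on the compact set $E$. Hence it is a diffeomorphism on a neighborhood of $E$. $\square$ (Theorem A.3)

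## 4. The Analytic Case

Assume the hypotheses of Theorem A.4. Call a stable or unstable curve *good* if it lies in $\operatorname{supp}\mu$, contains no periodic point, and $h$ is real-analytic along it. Iterates of good curves are good.

Almost every point has two good curves. Analyticity is Lemma 3.1. A typical curve contains no periodic point because $\mu$ has no atoms. The conditional measures have positive densities, so a neighborhood of a typical point in its curve lies in $\operatorname{supp}\mu$. This spreads to the whole curve as in the proof of Lemma 3.1.

Let $p\in\mathcal P_\mu$ be a saddle constructed in the proof of Proposition 2.3. Let $F=f^m$ and $G=g^m$, where $m$ is twice its period. By Moser's theorem there are analytic coordinates at $p$ and at $h(p)$ in which
$$F(x,y)=\Big(x\Lambda(xy),\frac{y}{\Lambda(xy)}\Big),\qquad G(x,y)=\Big(x\Lambda_*(xy),\frac{y}{\Lambda_*(xy)}\Big).$$
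The multipliers agree, so $\Lambda(0)=\Lambda_*(0)=\lambda>1$.

Let $R=[-c,c]^2$ be so small that these formulas hold on $R$ and on $h(R)$, with $\Lambda,\Lambda_*>1$. A *crossing arc* is an arc in $R$ of one of two kinds: an arc of a good unstable curve which crosses the $y$-axis, or an arc of a good stable curve which crosses the $x$-axis. The crossing must be transverse and lie in the interior of $R$. Both kinds exist for every $c$, because $p$ is related to $\mu$.

**Lemma 4.1.** *For small $c$ there is a real-analytic local diffeomorphism $H$, defined near $R$, which equals $h$ on every crossing arc.*

*Proof.* Let $\gamma^u$ and $\gamma^s$ be an unstable and a stable crossing arc. Neither contains $p$. So $\omega=xy$ is an analytic parameter on each of them near its crossing. Write
$$\gamma^u(\omega)=\Big(\frac{\omega}{Y},\,Y\Big),\qquad h(\gamma^u(\omega))=\Big(\frac{A}{Y_*},\,Y_*\Big),$$
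$$\gamma^s(\omega)=\Big(X,\,\frac{\omega}{X}\Big),\qquad h(\gamma^s(\omega))=\Big(X_*,\,\frac{B}{X_*}\Big).$$
The homeomorphism $h$ preserves the origin and the two local axes. Hence $X,Y,X_*,Y_*,A,B$ are analytic functions of $\omega$, the first four do not vanish at $0$, and $A(0)=B(0)=0$.

For large $n$ the equation
$$\omega\,\Lambda(\omega)^n=X(\omega)Y(\omega)\tag{4.1}$$
has a solution $\omega_n$ with $\lambda^n\omega_n\to X(0)Y(0)\neq0$. To see this, substitute $\omega=\lambda^{-n}\tau$ and use the intermediate value theorem. Equation (4.1) says that $F^n(\gamma^u(\omega_n))=\gamma^s(\omega_n)$. Along this orbit $|x|$ increases and $|y|$ decreases, so the orbit stays in $R$.

Apply $h$ and the formula for $G$. At $\omega=\omega_n$ we get
$$A=B,\qquad A\,\Lambda_*(A)^n=X_*Y_* .\tag{4.2}$$
Thus $A\equiv B$. Dividing (4.2) by (4.1),
$$\frac{A}{\omega}\Big(\frac{\Lambda_*(A)}{\Lambda}\Big)^n=\frac{X_*Y_*}{XY}\qquad\text{at }\omega=\omega_n.$$
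The $n$-th power tends to $1$, since $n\omega_n\to0$. So $A'(0)\ne0$, and the functions
$$\varphi=\log\frac{\Lambda_*(A)}{\Lambda},\qquad\psi=\log\frac{\omega X_*Y_*}{AXY}$$
are analytic at $0$. They satisfy $n\varphi(\omega_n)=\psi(\omega_n)$.

Suppose that $\varphi\not\equiv0$. Then $\psi/\varphi$ is meromorphic at $0$. Its values at $\omega_n$ are either bounded or grow at least like $\lambda^n$. But these values equal $n$, a contradiction. Hence $\varphi\equiv0$, and then $\psi\equiv0$. We have shown that
$$A=B,\qquad b:=\frac{Y_*}{Y}=\frac{BX}{\omega X_*}.$$

In both identities the left side depends only on $\gamma^u$ and the right side only on $\gamma^s$. So the germs $A$ and $b$ depend on neither arc. Define
$$H(x,y)=\Big(x\,\frac{A(xy)}{xy\;b(xy)},\ y\,b(xy)\Big).$$
This map is analytic near the origin, and its derivative there is invertible. It equals $h$ near the crossing point of every crossing arc. Decrease $c$ so that $H$ is a local diffeomorphism near $R$. By analytic continuation, $H=h$ along the whole of every crossing arc. $\square$ (Lemma 4.1)

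It remains to fill the holes between the crossing arcs.

**Lemma 4.2.** *For small $c$ there is an open set $Q\subset R$, meeting $\operatorname{supp}\mu$, such that $h=H$ on $Q\cap\operatorname{supp}\mu$.*

*Proof.* By the construction of $p$ there is a compact set $K'$ of positive measure whose local unstable curves vary continuously and cross $W^s(p)$ transversally. Its local stable curves cross $W^u(p)$ in the same way.

Almost every backward orbit visits $K'$ infinitely often. By the inclination lemma, almost every unstable curve therefore accumulates on the local unstable manifold of some point of the orbit of $p$. So the diameters of almost all unstable curves are bounded below by a positive constant. Take $R$ of smaller diameter.

Each curve has zero area, so $K'$ meets uncountably many good unstable curves. By the inclination lemma each of them has an iterate containing a crossing arc which is a graph over $[-c,c]$ of slope at most $1/2$. We obtain an uncountable family $\mathcal U$ of disjoint horizontal graphs. Likewise we obtain an uncountable family $\mathcal S$ of disjoint vertical graphs in good stable curves. On all of them $h=H$.

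Each family is ordered by the integrals of its graphs, and the graphs are uniformly Lipschitz. Hence all but countably many graphs are uniform limits, from both sides, of graphs in the same family. Choose two such graphs in $\mathcal U$ and two in $\mathcal S$. Let $Q$ be the open quadrilateral which they bound. It is crossed by other graphs of $\mathcal U$, so it meets $\operatorname{supp}\mu$.

For almost every $z\in Q$ the curve $W^u(z)$ is good, is disjoint from the horizontal sides of $Q$, and is not contained in $Q$. So it contains a compact arc in $\overline Q$ from $z$ to a vertical side. This arc meets infinitely many graphs of $\mathcal S$. Thus the maps $h$ and $H$, both analytic along the arc, agree at infinitely many of its points. Hence $h(z)=H(z)$. By continuity this holds on all of $Q\cap\operatorname{supp}\mu$. $\square$ (Lemma 4.2)

*Proof of Theorem A.4.* Let $\Omega$ be the set of points of $\operatorname{supp}\mu$ near which $h|\operatorname{supp}\mu$ extends to a real-analytic local diffeomorphism. It is relatively open. It is invariant because $f$ and $g$ are analytic, and it is nonempty by Lemma 4.2. So $\mu(\Omega)>0$, and ergodicity gives $\mu(\Omega)=1$. $\square$ (Theorem A.4)

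## Appendix

Let $\mu$ be an ergodic hyperbolic measure of a $C^r$ diffeomorphism $f$, $r\ge2$, with exponents $\chi_1\ge\dots\ge\chi_d$. Split $\mathbb R^d=\mathbb R^u\oplus\mathbb R^s$ according to their signs. Put $|v|=\max(|v^u|,|v^s|)$, with Euclidean norms on the factors, and $B(t)=\{|v|\le t\}$.

**Pesin Charts** ([BP], [LY]). *For every small $\epsilon>0$ there are, on an invariant set of full measure, measurable radii $\rho(x)>0$ and measurable linear isomorphisms $L_x:\mathbb R^d\to T_xM$ of bounded norm, such that $\Phi_x=\exp_x\circ L_x$ and $f_x=\Phi_{f(x)}^{-1}\circ f\circ\Phi_x$ satisfy:*

- (C1) *$Df_x(0)$ is block diagonal, with one block for each distinct exponent $\chi_i$. The singular values of that block lie in $[e^{\chi_i-\epsilon},e^{\chi_i+\epsilon}]$.*
- (C2) *$\|Df_x(v)-Df_x(0)\|\le\epsilon$ for $v\in B(\rho(x))$.*
- (C3) *$\rho(f^{\pm1}(x))\ge e^{-\epsilon}\rho(x)$.*

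The radii are taken so small that the boxes and their images lie in a fixed ball on which all the $\Phi_x$ are embeddings.

**Stable Manifold Theorem** ([BP]). *There is a $C^r$ graph through $0$ over $\{v^s:|v^s|\le\rho(x)/2\}$, of slope at most $1/3$, which contains every $v_0\in B(\rho(x)/2)$ that starts an infinite chart orbit. Denote its image under $\Phi_x$ by $W^s_{loc}(x)$. For almost every $x$, the set $W^s(x)$ of points whose orbits approach that of $x$ exponentially fast is an injectively immersed manifold, equal to the increasing union of the discs $f^{-n}(W^s_{loc}(f^n(x)))$. Its intrinsically compact subsets shrink to points under iteration.*

The corresponding statements hold for $W^u$. The graphs come from the Hadamard–Perron theorem. That theorem applies to any sequence of maps fixing $0$ whose derivatives stay within $2\epsilon$ of matrices as in (C1), on boxes whose radii satisfy (C3).

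A measure with a positive exponent is an *SRB measure* if its conditional measures on unstable manifolds are absolutely continuous. Let $J^u$ be the Jacobian of $f$ along unstable manifolds. For $z\in W^u(x)$ put
$$\Delta(x,z)=\prod_{i\ge1}\frac{J^u(f^{-i}(x))}{J^u(f^{-i}(z))}.$$

**Entropy Formula** ([LS], [LY]). *A measure with a positive exponent is SRB if and only if its entropy equals the sum of its positive exponents. Absolutely continuous invariant measures satisfy this equality. For an SRB measure there is a measurable partition $\xi$ such that, for almost every $x$, the atom $\xi(x)$ is a neighborhood of $x$ in $W^u(x)$, and the conditional measure on it has density proportional to $\Delta(x,\cdot)$.*

When $W^u(x)$ is a curve, its *affine parameter* is
$$t_x(y)=\int_x^y\Delta(x,z)\,dz,$$
where $dz$ is oriented arc length; see [KK]. It satisfies $t_{f(x)}\circ f=\pm J^u(x)\,t_x$. The derivatives of $f^{-i}$ along the curve decay exponentially, while the $C^r$ norms of the local curves along the orbit grow subexponentially. So the product $\Delta$ converges locally in $C^{r-1}$, and $t_x$ is a $C^r$ coordinate.

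If $f$ is real-analytic, we use an analytic metric, and the radii can be chosen so that (C2) holds on complex boxes. The graph transform and the product $\Delta$ then converge uniformly on complex discs. So $W^u(x)$ and $t_x$ are real-analytic.

**Moser's Theorem** ([Mo]). *Near a saddle fixed point with positive eigenvalues, a real-analytic area preserving map of a surface takes the form $(x,y)\mapsto(x\Lambda(xy),\,y/\Lambda(xy))$ in suitable real-analytic coordinates, with $\Lambda$ real-analytic.*

## References

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[DKL] J. De Simoi, V. Kaloshin, M. Leguil, *Marked length spectral determination of analytic chaotic billiards with axial symmetries*, Invent. Math. **233** (2023).

[HHTU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, *Uniqueness of SRB measures for transitive diffeomorphisms on surfaces*, Commun. Math. Phys. **306** (2011), 35–49.

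[J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana **4** (1988), 187–193.

[K1] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. **110** (1979), 529–547.

[K2] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS **51** (1980), 137–173.

[KK] B. Kalinin, A. Katok, *Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori*, J. Mod. Dyn. **1** (2007), 123–146.

[KS] B. Kalinin, V. Sadovskaya, *Periodic data rigidity for cocycles and hyperbolic automorphisms*, arXiv:2604.13401.

[L1] R. de la Llave, *Invariants for smooth conjugacy of hyperbolic dynamical systems II*, Commun. Math. Phys. **109** (1987), 369–378.

[L2] R. de la Llave, *Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems*, Commun. Math. Phys. **150** (1992), 289–320.

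[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Erg. Th. & Dyn. Sys. **2** (1982), 203–219.

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. **122** (1985), 509–539.

[MM] J. M. Marco, R. Moriyón, *Invariants for smooth conjugacy of hyperbolic dynamical systems I*, Commun. Math. Phys. **109** (1987), 681–689.

[Mo] J. Moser, *The analytic invariants of an area-preserving mapping near a hyperbolic fixed point*, Comm. Pure Appl. Math. **9** (1956), 673–692.

[NT] M. Nicol, A. Török, *Whitney regularity for solutions to the coboundary equation on Cantor sets*, Math. Phys. Electron. J. **13** (2007).

[O] O. V. Osterman, *On length spectrum rigidity of dispersing billiard systems*, arXiv:2208.12244.

[PR] A. A. Pinto, D. A. Rand, *Geometric measures for hyperbolic sets on surfaces*, arXiv:math/0605402.

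[SS] M. Shub, D. Sullivan, *Expanding endomorphisms of the circle revisited*, Erg. Th. & Dyn. Sys. **5** (1985), 285–289.

[W] Z. J. Wang, *Global periodic-data rigidity for irreducible toral automorphisms*, arXiv:2606.29603.

[WS] Z. Wang, W. Sun, *Lyapunov exponents of hyperbolic measures and hyperbolic periodic orbits*, Trans. Amer. Math. Soc. **362** (2010), 4267–4282.

[Y] L.-S. Young, *Dimension, entropy and Lyapunov exponents*, Erg. Th. & Dyn. Sys. **2** (1982), 109–124.
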